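# Calogero–Moser cells in type B via Khovanov's diagram algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Calogero–Moser left cells of the Weyl group of type $B$ with equal parameters are its Kazhdan–Lusztig left cells, as conjectured by Bonnafé and Rouquier. For arbitrary positive parameters, we show that the cells are given by domino insertion and afford Lusztig's constructible characters. The proof transports the Gaudin operators of type $B$ to a Hecke algebra of level two, where the spectrum of every simple module turns out to be irreducible. We also obtain the cellular characters in type $D$.

**Contents.** 1. Introduction. 2. Combinatorics of bipartitions. 3. Gaudin elements in the Hecke algebra. 4. Cellular characters via level two. 5. The real spectrum. 6. Local analysis of eigenlines. 7. Applications.

## 1. Introduction

The *left cells* of a finite Coxeter group $W$ were defined by Kazhdan and Lusztig using the canonical basis of its Hecke algebra. They partition $W$, and each of them carries a representation of $W$. Bonnafé and Rouquier [BR] found a second partition of this kind, which comes from the ramification of the Calogero–Moser space and makes sense for every complex reflection group. They conjectured that for Coxeter groups these *Calogero–Moser left cells* are the Kazhdan–Lusztig left cells, with the same characters.

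The conjecture was proved for symmetric groups by Brochier, Gordon and White [BGW], and for dihedral groups with equal parameters in [BG]. Type $B_2$ is treated in [BR], and characters in further small ranks were computed in [BT]. For the series $B_n$, Gordon and Martino [GM] determined the coarser partition of the irreducible characters into families. Lacabanne [La] and Jacon and Lacabanne [JL] related the characters of left cells to a Fock space, and expressed each constructible character as a sum of such characters. To our knowledge, neither the cells nor their characters were known for general $n$ and general parameters.

The purpose of this article is to determine both, and so to prove the conjecture for $B_n$ with equal parameters.

To state the results, let $W$ act on a Euclidean space $\mathfrak h$, and fix a $W$-invariant function $\alpha\mapsto c_\alpha>0$ on the roots. For $\xi,v^*\in\mathfrak h$ and regular $v$, define the *Gaudin elements* $\gamma_\xi(v)\in\mathbb CW$ and operators $D_\xi$ on $\mathbb CW$ by

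$$\gamma_\xi(v):=\sum_{\alpha>0}c_\alpha\frac{(\alpha,\xi)}{(\alpha,v)}\,s_\alpha,\qquad D_\xi(w):=(w\xi,v^*)\,w+w\,\gamma_\xi(v).\tag{1.1}$$

The $D_\xi$ commute with each other [BR]. When $v^*=0$, their generalised joint eigenspaces are left ideals. Call $v$ *generic* if the number of these ideals is as large as possible. Their characters for generic $v$ are the *cellular characters*.

Now take $v$ and $v^*$ in the fundamental chamber, with $v$ generic, and follow the path $(\theta c_\alpha,\,v,\,(1-\theta)v^*)$ for $0\le\theta\le1$. At $\theta=0$ the joint eigenvalues are the vectors $w^{-1}v^*$. They stay distinct for $\theta<1$ by Lemma 5.1. Let $p_w$ be the value at $\theta=1$ of the one starting from $w^{-1}v^*$. The *Calogero–Moser left cells* are the fibres of $w\mapsto p_w$, and the character of a cell is that of its eigenspace.

The Galois-theoretic definition of cells depends on a choice of prime ideal, and the conjecture asserts that some choice gives the Kazhdan–Lusztig cells. By [BR], a path as above singles out a choice, whose cells are the ones just described; see also [BG, BGW]. We have normalised signs so that the cell $\{1\}$ affords the trivial character.

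Let $W=W_n$ be the group of signed permutations, of type $B_n$. After rescaling, the parameter is $c>0$ on the sign changes and $1$ on the other reflections.

**Theorem 1.1.** *For every $c>0$, the cellular characters of $W_n$ are exactly its constructible characters.*

For $r\ge0$, let $Q_r(w)$ be the recording tableau of $w$ under domino insertion with $2$-core $(r,r-1,\dots,1)$. Its shape is identified with a bipartition $\lambda$ of $n$, and so labels an irreducible character $\chi_\lambda$.

**Theorem 1.2.** *Let $r$ be the integer part of $c$.*

1. *If $c\notin\mathbb Z$, the Calogero–Moser left cells of $W_n$ are the fibres of $Q_r$.*
2. *If $c=r$, they are the classes of the equivalence relation generated by having the same $Q_{r-1}$ or the same $Q_r$.*

*The character of a cell is the sum of the $\chi_\lambda$ over the shapes $\lambda$ of the distinct tableaux $Q_r(w)$ for $w$ in that cell.*

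For $c=1$ this is the known description of the Kazhdan–Lusztig left cells, so the conjecture follows (Corollary 7.1). For general $c$ it is the description of those cells predicted in [BGIL]. We do not prove that prediction, so for unequal parameters the comparison with Kazhdan–Lusztig cells is conditional on it. In type $D$ we determine the characters but not the partition (Theorem 7.2).

The guiding idea comes from Brundan and Stroppel [BS]. They match parabolic category $\mathcal O$ with Khovanov's diagram algebra by passing both through the degenerate cyclotomic Hecke algebra of level two. We use the same algebra as a bridge between Gaudin operators and cup diagrams. A change of basis turns the Gaudin elements of $W_n$ into Cherednik's trigonometric ones, which live in the Hecke algebra and therefore act on its simple modules. The diagram calculus then forces the spectrum of each simple module to be a single Galois orbit without multiplicities. Cellular characters thus become columns of the decomposition matrix.

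To find the cells themselves, we follow eigenlines through a degeneration in which they trace out a growth diagram. Degenerating to Jucys–Murphy elements is an idea taken from [HKRW, BGW, JL]. Combining self-adjointness with a bound on eigenspaces goes back to [MTV].

*Notation.* We write $t_i$ for the $i$th sign change, $s_{ij}$ for a transposition, $s_i:=s_{i,i+1}$ and $\bar s_{ij}:=s_{ij}t_it_j$. The fundamental chamber is $0<v_1<\dots<v_n$. We allow $c=0$ in §§2–4.

## 2. Combinatorics of bipartitions

This section collects the combinatorial facts needed later.

**Tableaux.** Let $\lambda=(\lambda^+,\lambda^-)$ be a bipartition. The box in row $a$ and column $b$ of $\lambda^\pm$ has *residue* $b-a\pm c/2$. Put

$$g_i(v):=\tfrac12v_i\gamma_{e_i}(v)=\frac c2t_i+\frac12\sum_{j\ne i}\Big(\frac{v_i}{v_i-v_j}s_{ij}+\frac{v_i}{v_i+v_j}\bar s_{ij}\Big).\tag{2.1}$$

As all the ratios $v_k/v_{k+1}$ tend to zero, $g_i(v)$ tends to the Jucys–Murphy element

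$$J_i:=\frac c2t_i+\frac12\sum_{j<i}(s_{ij}+\bar s_{ij}).$$

The representation $\chi_\lambda$ has a Young basis indexed by the standard bitableaux of shape $\lambda$. On a basis vector, $J_i$ acts by the residue of the box containing $i$, and $t_i$ acts by $\pm1$ if that box lies in $\lambda^\pm$.

If $c\notin\mathbb Z$, the addable boxes of a bipartition have distinct residues, as do the removable boxes. A standard bitableau is then determined by its residue sequence.

**The Hecke algebra of level two.** The degenerate affine Hecke algebra $H_n$ is generated by $\mathbb CS_n$ and commuting elements $x_1,\dots,x_n$, with $x_{i+1}=s_ix_is_i+s_i$ and $s_ix_j=x_js_i$ for $j\ne i,i+1$. For a finite dimensional module $M$, let $\operatorname{ch}M(\mathbf i)$ be the dimension of the generalised eigenspace of $(x_1,\dots,x_n)$ for $\mathbf i=(i_1,\dots,i_n)$. The characters of the simple modules are linearly independent [K, Chapter 5].

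Assume in this subsection that $c\in\mathbb Z_{\ge0}$, and let $I:=\mathbb Z+c/2$. The Chevalley generator $f_i$ of $\mathfrak{sl}_\infty$, for $i\in I$, acts on the vector space with basis all bipartitions by adding a box of residue $i$ in all possible ways. The empty bipartition $\varnothing$ generates the irreducible module $V$ of highest weight $\Lambda=\Lambda_{c/2}+\Lambda_{-c/2}$. Write $f_{\mathbf i}:=f_{i_n}\cdots f_{i_1}$. The coefficient of $\lambda$ in $f_{\mathbf i}\varnothing$ counts the standard bitableaux of shape $\lambda$ with residue sequence $\mathbf i$.

Given $\lambda$, mark the points $\lambda_k^+-k+\frac{1+c}2$ of a number line by $\vee$ and the points $\lambda_k^--k+\frac{1-c}2$ by $\wedge$, for all $k\ge1$. Ignore the points marked twice, and repeatedly join neighbouring pairs $\vee\wedge$ by cups. Let $B_n$ be the set of bipartitions of $n$ for which every $\wedge$ gets joined. For $b\in B_n$, let

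$$C_b=\sum_\lambda d_{\lambda b}\,\lambda$$

be the sum of the bipartitions obtained from $b$ by exchanging the marks at the two ends of any subset of its cups.

**Theorem 2.1** (Brundan–Stroppel). *The $C_b$ for $b\in B_n$ form a basis of the degree $n$ part of $V$. The simple modules of $H_n/\langle x_1^2-c^2/4\rangle$ can be labelled as $L_b$, for $b\in B_n$, so that the following hold.*

1. *$f_{\mathbf i}\varnothing=\sum_b\operatorname{ch}L_b(\mathbf i)\,C_b$ for all $\mathbf i\in I^n$.*
2. *Each $C_b$ is a monomial $f_{i_s}^{(k_s)}\cdots f_{i_1}^{(k_1)}\varnothing$ in divided powers, with all $k_a\in\{1,2\}$.*

*Proof.* Use [BS] with both exterior powers large, shift the residues and set $q=1$. The basis and the simple modules are described in [BS, §§8–9]. There the Specht module for $\lambda$ has a basis of standard bitableaux and contains $L_b$ with multiplicity $d_{\lambda b}$. This gives (1).

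By [BS, Lemma 3.10], each $b\ne\varnothing$ is the end of an edge $b'\xrightarrow{i}b$ in the crystal graph, with $b'\in B_{n-1}$. By [BS, Lemma 3.4] we have $f_iC_{b'}=C_b$, unless this edge closes a cup. In that case it is preceded by an edge $b''\xrightarrow{i}b'$, and $f_i^{(2)}C_{b''}=C_b$. Now (2) follows by induction. ∎

**Theorem 2.2** (Lusztig [L2, Chapter 22], Leclerc–Miyachi [LM]). *If $c$ is a positive integer, the constructible characters of $W_n$ are the $\sum_\lambda d_{\lambda b}\chi_\lambda$ for $b\in B_n$. If $c\notin\mathbb Z$, they are the irreducible characters.*

In either case the constructible characters are linearly independent.

**Growth diagrams.** Suppose $r<c<r+1$ and $w\in W_n$. Define bipartitions $\kappa(i,j)$ for $0\le i,j\le n$, empty if $i=0$ or $j=0$, as follows. Given

$$\kappa=\kappa(i-1,j-1),\qquad\nu=\kappa(i-1,j),\qquad\nu'=\kappa(i,j-1),$$

the next term $\rho=\kappa(i,j)$ is determined by three rules.

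- **(G1)** If $w(i)=j$ (resp. $w(i)=-j$), then $\kappa=\nu=\nu'$, and $\rho/\nu$ is the addable box of largest (resp. smallest) residue.
- **(G2)** If $\nu=\nu'\ne\kappa$ and $\nu/\kappa$ is the removable box of $\nu$ with the $k$th largest residue, then $\rho/\nu$ is the addable box with the $(k+1)$th largest residue.
- **(G3)** Otherwise $\rho=\nu\cup\nu'$.

The chains $\kappa(n,\cdot)$ and $\kappa(\cdot,n)$ are standard bitableaux $P_r(w)$ and $Q_r(w)$. They depend on $c$ only through $r$.

**Lemma 2.3.** *Identify bipartitions with partitions having $2$-core $(r,\dots,1)$ by taking $2$-quotients. Then* (G1)–(G3) *are the local rules of domino insertion* [vL].

*Proof.* Take $c=r+\frac12$. A box of residue $a$ then corresponds to a domino on the diagonals $2a\pm\frac12$. Rules (G1) and (G3) are the usual ones. The remaining rule of domino insertion bumps a horizontal domino to the next row and a vertical one to the next column.

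Encode a partition $\mu$ by beads at the points $\mu_k-k+\frac12$, and slide a window of two consecutive places from right to left. The number of beads in the window goes from $0$ to $2$, rising at each addable domino and falling at each removable one. Steps between $0$ and $1$ are horizontal dominoes, and steps between $1$ and $2$ are vertical ones. So the $(k+1)$th addable domino directly follows the $k$th removable one if the latter is horizontal, and directly precedes it otherwise. This is the bumping rule. ∎

We call the classes described in Theorem 1.2 *combinatorial cells*. To each one we attach the sum of the $\chi_\lambda$ over the shapes of its distinct tableaux $Q_r(w)$. These characters add up to the regular character.

**Theorem 2.4.**

1. (Pietraho [P1, P2].) *If $c$ is a positive integer, the character attached to each combinatorial cell is constructible.*
2. (Garfinkle [Ga], McGovern [M], Pietraho [P1].) *If $c=1$, the combinatorial cells are the Kazhdan–Lusztig left cells, and the attached characters are those of the cell modules.*

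## 3. Gaudin elements in the Hecke algebra

In this section we show that every $L_b$ has irreducible spectrum. The method is to reduce to calculations in $H_2$ and $H_3$.

**Spectral polynomials.** For indeterminates $u_1,\dots,u_n$, let $y_i:=x_i-\sum_{j<i}s_{ij}$ and

$$G_i:=y_i+\sum_{j\ne i}\frac{u_i}{u_i-u_j}s_{ij}=x_i+\sum_{j\ne i}\frac{u_{\min(i,j)}}{u_i-u_j}s_{ij}.\tag{3.1}$$

These are the coefficients of Cherednik's trigonometric connection, and they commute [C]. We have $wy_iw^{-1}=y_{w(i)}$ for $w\in S_n$. So the $G_i$ are permuted when $S_n$ acts both by conjugation and on the $u_i$.

Put $z_i:=u_i/u_{i+1}$. Let $R$ be $\mathbb C[z_1,\dots,z_{n-1}]$ with all the elements $1-z_iz_{i+1}\cdots z_j$ inverted, and let $K$ be its field of fractions. Then $G_i\in R\otimes H_n$, and $G_i=x_i$ at $z=0$. For a finite dimensional $H_n$-module $M$, define

$$\Phi_M:=\det\Big(X-\sum_i\xi_iG_i\;\Big|\;M\Big)\in R[\xi_1,\dots,\xi_n,X].$$

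This is multiplicative in short exact sequences. Over $\overline K$ it is the product of the terms $X-(\xi,p)$ over the joint eigenvalues $p$, counted with multiplicity. It is irreducible over $K$ exactly when these eigenvalues are distinct and Galois conjugate.

By a *factor* we mean a factor $\varphi\in K[\xi,X]$ that is monic in $X$. As $R$ is a unique factorisation domain, $\varphi$ has coefficients in $R$. We may therefore define its *character* by

$$\varphi|_{z=0}=\prod_{\mathbf i}\big(X-(\xi,\mathbf i)\big)^{\operatorname{ch}\varphi(\mathbf i)}.$$

Clearly $0\le\operatorname{ch}\varphi\le\operatorname{ch}\Phi_M=\operatorname{ch}M$.

**Lemma 3.1.** *Let $n=k_1+\dots+k_s$, and set $z_i=0$ for $i=k_1,\,k_1+k_2,\dots$. Then $\Phi_M$ becomes the product of the spectral polynomials of the composition factors $M_1\boxtimes\dots\boxtimes M_s$ of the restriction of $M$ to $H_{k_1}\otimes\dots\otimes H_{k_s}$. Such a polynomial is irreducible whenever all the $\Phi_{M_a}$ are.*

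*Proof.* In the second formula of (3.1), the terms with $i$ and $j$ in different parts vanish. This proves the first statement. The eigenvalues on $M_1\boxtimes\dots\boxtimes M_s$ are the concatenations of those on the $M_a$. The latter are algebraic over fields generated by disjoint sets of variables, so the Galois groups act on them independently. ∎

**Small rank.** We use the following facts from [K, Chapters 4 and 6]. If $i-j\ne\pm1$, there is one simple $H_2$-module with eigenvalues $\{i,j\}$, and its character is $(i,j)+(j,i)$. If $i-j=\pm1$, there are two, both one dimensional. In that case there are also two simple $H_3$-modules with eigenvalues $\{i,i,j\}$, with characters

$$2(i,i,j)+(i,j,i)\qquad\text{and}\qquad2(j,i,i)+(i,j,i).\tag{3.2}$$

**Lemma 3.2.** *All these modules have irreducible spectral polynomials.*

*Proof.* Consider a two dimensional simple $H_2$-module. We have $G_1=x_1+\tau s_1$ with $\tau=z_1/(z_1-1)$. The element $x_1+x_2$ acts as a scalar and $s_1$ has trace $0$, so the relation $x_2s_1=s_1x_1+1$ gives $\operatorname{tr}(x_1s_1)=-1$. Thus $G_1$ has trace $i+j$ and determinant $ij+\tau-\tau^2$. Its discriminant is

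$$(2\tau-1)^2+(i-j)^2-1,$$

which is not a square in $\mathbb C(\tau)$.

Now let $M$ be as in (3.2), and suppose that $\Phi_M$ is reducible. It then has a linear factor $\varphi=X-(\xi,p)$. By Lemma 3.1 and the previous paragraph, a sequence with two equal neighbours occurs an even number of times in the character of any factor. Hence $\operatorname{ch}\varphi=(i,j,i)$. As this sequence occurs only once in $M$, the linear factor is unique, so it is invariant under $S_3$.

The operator $(1-z_1)G_2$ is regular near $(z_1,z_2)=(1,0)$ and equals $s_1$ along $z_1=1$. Its eigenvalue $(1-z_1)p_2$ is integral over the local ring, so it is regular there too. Along $z_1=1$ it is therefore a constant $\epsilon_1\in\{\pm1\}$. On $z_2=0$, the factor $\varphi$ comes from the one dimensional $H_2$-module with character $(i,j)$, on which $s_1$ acts as $j-i$. So $\epsilon_1=j-i$.

In the same way, $(1-z_2)p_3$ takes the constant value $\epsilon_2=i-j$ along $z_2=1$. But invariance under a $3$-cycle gives $\epsilon_1=\epsilon_2$, a contradiction. ∎

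**The irreducibility theorem.** Assume for the rest of the section that $c\in\mathbb Z_{\ge0}$. The next lemma adapts the familiar proof of the Serre relations for characters of modules, as in [K], to characters of factors.

**Lemma 3.3.** *Let $\varphi$ be a factor of $\Phi_{L_b}$. There is a linear form $F$ on the degree $n$ part of $V$ such that $\operatorname{ch}\varphi(\mathbf i)=F(f_{\mathbf i}\varnothing)$ for all $\mathbf i\in I^n$.*

*Proof.* View $\operatorname{ch}\varphi$ as a linear form on words in the $f_i$. Apply Lemma 3.1 with one part equal to $2$ or $3$ and all other parts equal to $1$. Fix the residues outside the large part. Inside it, fix the multiset $\{i,j\}$ with $|i-j|>1$, or $\{i,i,j\}$ with $|i-j|=1$.

By Lemma 3.2, the composition factors with these residues have irreducible spectral polynomials. The specialisation of $\varphi$ therefore contains each such polynomial to some whole power. So the corresponding part of $\operatorname{ch}\varphi$ is a sum of characters $(i,j)+(j,i)$, or of characters (3.2). These vanish on $f_if_j-f_jf_i$ and on $f_i^2f_j-2f_if_jf_i+f_jf_i^2$, respectively. Thus $\operatorname{ch}\varphi$ descends to $U(\mathfrak n^-)$.

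The kernel of $U(\mathfrak n^-)\to V$ is spanned by the words $f_{\mathbf i}$ for which $\mathbf i$ starts with $(\Lambda,\alpha_i)+1$ copies of some $i$. For these we have $\operatorname{ch}L_b(\mathbf i)=0$ by Theorem 2.1(1), and hence $\operatorname{ch}\varphi(\mathbf i)=0$. ∎

**Theorem 3.4.** *The polynomials $\Phi_{L_b}$ for $b\in B_n$ are irreducible and pairwise distinct.*

*Proof.* They are distinct because their characters are. Let $\varphi\ne1$ be a factor of $\Phi_{L_b}$, and take $F$ as in Lemma 3.3.

Suppose $b'\ne b$. By Theorem 2.1(2), there is an $\mathbf i$ for which $f_{\mathbf i}\varnothing$ is a non-zero multiple of $C_{b'}$. Then $\operatorname{ch}L_b(\mathbf i)=0$, so $\operatorname{ch}\varphi(\mathbf i)=0$ and $F(C_{b'})=0$. It follows from Theorem 2.1(1) that

$$\operatorname{ch}\varphi=q\operatorname{ch}L_b,\qquad\text{where }q:=F(C_b)\text{ satisfies }0<q\le1.$$

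Now write $C_b$ as in Theorem 2.1(2), and let $\mathbf i=(i_1^{k_1},\dots,i_s^{k_s})$. Then $\operatorname{ch}L_b(\mathbf i)=k_1\cdots k_s$. Only one simple module over $H_{k_1}\otimes\dots\otimes H_{k_s}$ involves $\mathbf i$. Its character is $k_1\cdots k_s\,\mathbf i$, and its spectral polynomial is irreducible by Lemmas 3.1 and 3.2. Hence $\operatorname{ch}\varphi(\mathbf i)$ is divisible by $k_1\cdots k_s$. So $q$ is an integer, which forces $q=1$ and $\varphi=\Phi_{L_b}$. ∎

## 4. Cellular characters via level two

We now connect the previous section to the group $W_n$.

**A change of basis.** Put $u_i:=v_i^2$ and $\pi_i^\pm:=(1\pm t_i)/2$.

**Lemma 4.1.** *There is a homomorphism $\omega:H_n\to\mathbb CW_n$ which is the identity on $S_n$ and satisfies*

$$\omega(y_i)=\frac c2t_i-\sum_{j\ne i}s_{ij}\pi_i^-\pi_j^+.\tag{4.1}$$

*Moreover, $\omega(G_i)=h\,g_i(v)\,h^{-1}$, where $h:=\prod_k(\pi_k^++v_k\pi_k^-)$.*

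*Proof.* In (2.1), the terms involving $j$ add up to

$$\frac{u_i}{u_i-u_j}\,s_{ij}(\pi_i^+\pi_j^++\pi_i^-\pi_j^-)+\frac{v_iv_j}{u_i-u_j}\,s_{ij}(\pi_i^+\pi_j^-+\pi_i^-\pi_j^+).$$

Conjugation by $h$ fixes the first summand. It multiplies $s_{ij}\pi_i^+\pi_j^-$ by $v_i/v_j$ and $s_{ij}\pi_i^-\pi_j^+$ by $v_j/v_i$. Writing $\eta_i$ for the right hand side of (4.1), we obtain

$$h\,g_i(v)\,h^{-1}=\eta_i+\sum_{j\ne i}\frac{u_i}{u_i-u_j}s_{ij}.$$

These elements commute, so their values $\eta_i+\sum_{j<i}s_{ij}$ at $z=0$ commute as well. The other relations of $H_n$ hold because $w\eta_iw^{-1}=\eta_{w(i)}$ for $w\in S_n$. ∎

**Proposition 4.2.** *For $c\in\mathbb Z_{\ge0}$, the cellular characters of $W_n$ are the $\sum_\lambda d_{\lambda b}\chi_\lambda$ for $b\in B_n$.*

*Proof.* Let $M_\lambda$ be the pull-back of $\chi_\lambda$ along $\omega$. By Lemma 4.1, $\Phi_{M_\lambda}$ is the characteristic polynomial of $\sum_i\xi_ig_i(v)$ on $\chi_\lambda$. Letting $z\to0$, we see that $\operatorname{ch}M_\lambda(\mathbf i)$ counts the standard bitableaux of shape $\lambda$ with residue sequence $\mathbf i$. By Theorem 2.1(1) and linear independence of characters, the composition factors of $M_\lambda$ are the $L_b$ with multiplicities $d_{\lambda b}$. Therefore

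$$\Phi_{M_\lambda}=\prod_b\Phi_{L_b}^{\,d_{\lambda b}}.$$

By Theorem 3.4, a joint eigenvalue $p$ belongs to exactly one $L_b$, where it has multiplicity one. So it has multiplicity $d_{\lambda b}$ on $\chi_\lambda$. This is also the multiplicity of $\chi_\lambda$ in the generalised $p$-eigenspace of $\mathbb CW_n$. ∎

**Proof of Theorem 1.1.** For integral $c$, combine Proposition 4.2 with Theorem 2.2. For $c\notin\mathbb Z$, the joint eigenvalues of the $J_i$ on $\bigoplus_\lambda\chi_\lambda$ are distinct. The same then holds for the $g_i(v)$ at generic $v$. So the cellular characters are the irreducible characters, and Theorem 2.2 applies again. ∎

## 5. The real spectrum

From now on $v$, $v^*$ and the parameters are real. The $D_\xi$ are then self-adjoint for the inner product in which $W$ is an orthonormal basis.

**Simplicity of the spectrum.** Introduce also the operators

$$D^*_\eta(w):=(wv,\eta)\,w+\gamma_\eta(v^*)\,w.$$

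**Lemma 5.1.** *If $v$ and $v^*$ are regular, then for any real parameters the joint eigenspaces of the $D_\xi$ are lines. These lines are also stable under the $D^*_\eta$.*

*Proof.* View elements of $\mathbb CW$ as functions $f$ on $W$. For $p\in\mathfrak h$, define

$$(Y_\xi f)(w):=(\xi,wp)f(w)-\sum_{\beta>0}c_\beta\frac{(\beta,\xi)}{(\beta,wv)}f(s_\beta w).\tag{5.1}$$

Evaluate the equation $D_\xi f=(\xi,p)f$ at $w$ and replace $\xi$ by $w^{-1}\xi$. This shows that $f$ is a $p$-eigenvector of the $D_\xi$ exactly when it is a $v^*$-eigenvector of the $Y_\xi$.

Left translation by $g\in W$ conjugates $Y_\xi$ to $Y_{g\xi}$. So the eigenspaces of the $Y_\xi$ for the $|W|$ distinct eigenvalues $gv^*$ all have the same dimension. That dimension is therefore at most one.

For the last statement, we compute

$$[D_\xi,D_\eta^*](w)=\sum_{\alpha>0}c_\alpha(\alpha,\xi)(w\alpha^\vee,\eta)\,ws_\alpha-\sum_{\beta>0}c_\beta(\beta,\eta)(w\xi,\beta^\vee)\,s_\beta w.$$

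The two sums cancel on putting $\beta=\pm w\alpha$. ∎

**Lemma 5.2.** *Let $W=W_n$, $c\notin\mathbb Z$ and $v^*=0$. For every regular real $v$, each joint eigenspace of the $D_\xi$ is an irreducible left ideal.*

*Proof.* The operators (5.1) are the classical Dunkl operators along the orbit of $(v,p)$. Together with left translations and multiplication by linear functions of $wv$, they make $\mathbb CW$ into a module $L$ over the rational Cherednik algebra $\mathbf H$ at $t=0$ [EG]. The $p$-eigenspace is the common kernel of the $Y_\xi$. So it contains $\chi$ with multiplicity $\dim\operatorname{Hom}_{\mathbf H}(\Delta(\chi),L)$, where $\Delta(\chi)$ is the Verma module.

Since $c\notin\mathbb Z$, the centre $Z$ of $\mathbf H$ has smooth spectrum [Go, GM]. Hence $\mathbf H$ is an Azumaya algebra over $Z$, and the trivial idempotent $e\in\mathbb CW$ gives a Morita equivalence between them [EG].

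We now argue as in [Be]. The module $\Delta(\chi)$ is graded and generated by its lowest component $\chi$. So $Z$ acts on it through a non-negatively graded quotient with degree zero part $\mathbb C$. Let $\mathfrak m_\chi$ be the corresponding graded maximal ideal. The module $\Delta(\chi)/\mathfrak m_\chi\Delta(\chi)$ is semisimple and has a unique maximal graded submodule, so it is simple. By Nakayama's lemma, $e\Delta(\chi)$ is a cyclic $Z$-module. As $\dim eL=1$, the multiplicity above is at most one.

If the multiplicity is non-zero, then the point of $\operatorname{Spec}Z$ defined by $eL$ flows to $\mathfrak m_\chi$ under the action of $\mathbb C^\times$ given by the grading. Thus $L$ determines $\mathfrak m_\chi$, hence the simple module $\Delta(\chi)/\mathfrak m_\chi\Delta(\chi)$, hence $\chi$. ∎

**Labelling the eigenlines.** By Lemma 5.1, the eigenlines form a covering of the contractible space of real parameters and pairs $(v,v^*)$ in the chamber. We label them $\ell_w$, with eigenvalues $p_w(c,v,v^*)$, by continuation from the lines $\mathbb Cw$ at parameter zero. Rescaling shows that

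$$\ell_w(c,v,\sigma v^*)\to\mathbb Cw\qquad\text{as }\sigma\to\infty.$$

Each $p_w$ extends continuously to $v^*=0$. Indeed, its limit points at $(c,v,0)$ form a connected subset of the finite spectrum there. The vector $p_w$ of the introduction is $p_w(c,v,0)$.

## 6. Local analysis of eigenlines

In this section we follow the line $\ell_w$ from $\sigma=\infty$ to $\sigma=0$. Until the last subsection we assume that $r<c<r+1$.

**Stages and sectors.** For $0<\varepsilon<1$ and $\sigma>0$, take

$$v_k:=\varepsilon^{-nk},\qquad v_l^*:=\sigma\varepsilon^{-l},\qquad\tau_{kl}:=\tfrac12v_kv_l^*.$$

Let $A_k:=\frac12v_kD_{e_k}$ and $B_l:=\frac12v_l^*D^*_{e_l}$. If $w(k)=\pm l$, then

$$A_k(w)=\pm\tau_{kl}\,w+w\,g_k(v),\qquad B_l(w)=\pm\tau_{kl}\,w+g_l(v^*)\,w.\tag{6.1}$$

As $\varepsilon\to0$, both $g_k(v)$ and $g_k(v^*)$ tend to $J_k$, uniformly in $\sigma$.

Order the pairs $(k,l)$ lexicographically. Consecutive $\tau_{kl}$ then have ratio $1/\varepsilon$. The *stage* $(i,j,\tau)$ is the point of $[0,\infty]^{n^2}$ whose coordinates are $0$ before $(i,j)$, equal to $\tau$ at $(i,j)$, and $\infty$ after $(i,j)$. The stages form an arc from $(\infty,\dots,\infty)$ to $(0,\dots,0)$. They are exactly the limit points of $(\tau_{kl})$ as $\varepsilon\to0$.

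At a given stage, an entry $w(k)=\pm l$ is *frozen* if the coordinate $(k,l)$ is $\infty$. A *sector* consists of all elements of $W$ with a given set of frozen entries. For positions $k$ and values $l$ not involved in those entries, define operators $\bar A_k$ and $\bar B_l$ on the span of the sector as follows. In (6.1), replace $\tau_{kl}$ by the coordinate of the stage, replace $g$ by $J$, and discard the terms outside the sector.

Consider a stage $(i,j,\tau)$ with $\tau<\infty$. The entries in positions $k>i$ are frozen. Delete them, and renumber the remaining values as $1,\dots,i$. Let $m$ be the number of remaining values that were at most $j$. There are two kinds of sector.

In a sector of the *first kind*, position $i$ is frozen too. Deleting it identifies the sector with $W_{i-1}$. The $\bar A_k$ and $\bar B_l$ become right and left multiplication by the Jucys–Murphy elements. Their joint eigenspaces are lines, indexed by pairs of standard bitableaux of the same shape.

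A sector of the *second kind* is identified with

$$S=\{w\in W_i:|w(i)|\le m\}.$$

If the value $j$ was deleted, then $\tau$ plays no role and we set it to $0$. Let $\zeta\in S_i$ send $i$ to $m$ and be increasing on $1,\dots,i-1$. It commutes with $W_{m-1}$, and $y\otimes x\mapsto y\zeta x$ is an isomorphism

$$\mathbb CW_m\otimes_{\mathbb CW_{m-1}}\mathbb CW_{i-1}\xrightarrow{\ \sim\ }\mathbb CS.$$

Let $\Pi_\pm$ be the orthogonal projections of $\mathbb CW_m$ onto the spans of $\{y:y(m)=\pm m\}$, and put

$$N_\tau(y):=yJ_m+\tau(\Pi_+-\Pi_-)(y).$$

**Lemma 6.1.** *On a sector of the second kind, we have*

$$\begin{aligned}\bar A_k(y\otimes x)&=y\otimes xJ_k&&(k<i),&\qquad\bar A_i(y\otimes x)&=N_\tau(y)\otimes x,\\ \bar B_l(y\otimes x)&=J_ly\otimes x&&(l<m),&\bar B_l(y\otimes x)&=y\otimes J_{l-1}x\quad(l>m).\end{aligned}$$

*Proof.* The formulae on the left are clear. The operators on the right commute with left multiplication by $W_m$ and right multiplication by $W_{i-1}$, apart from the term in $\tau$, which is as claimed. So it suffices to apply them to $\zeta$.

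In $\zeta J_i$, the terms $\zeta s_{ki}$ and $\zeta\bar s_{ki}$ lie in $S$ only for $k<m$, and what remains is $J_m\zeta$. In $J_l\zeta$ for $l>m$, only the terms $s_{ml}\zeta$ and $\bar s_{ml}\zeta$ leave $S$, and what remains is $\zeta J_{l-1}$. ∎

It follows that the joint eigenspaces of the $\bar A_k$ for $k<i$ and the $\bar B_l$ for $l\ne m$ are indexed by the following data:

- a standard bitableau $Q$ of size $i-1$;
- a chain of bipartitions growing box by box from some $\nu$ of size $m-1$ to the shape of $Q$;
- a standard bitableau $P'$ of size $m-1$, of some shape $\nu'$.

The eigenspace is the multiplicity space $E(\nu',\nu)$ of $\chi_{\nu'}\boxtimes\chi_\nu$ in the $W_{m-1}$-bimodule $\mathbb CW_m$, and $\bar A_i$ acts on it as $N_\tau$. By the branching rule, $E(\nu',\nu)$ has a basis indexed by the bipartitions $\rho$ of $m$ containing $\nu$ and $\nu'$. The operator $N_0$ acts on the basis vector $\rho$ by the residue of $\rho/\nu$.

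**Lemma 6.2.** *For every real $\tau$, the operator $N_\tau$ has simple real spectrum on $E(\nu',\nu)$.*

*Proof.* It is self-adjoint. If $\nu\ne\nu'$, the space has dimension at most one. So assume $\nu=\nu'$ and $\tau\ne0$, the case $\tau=0$ being clear.

Write $e_\nu$ and $e_\rho$ for the central idempotents of $\mathbb CW_{m-1}$ and $\mathbb CW_m$. We may identify $E(\nu,\nu)$ with the span of the orthogonal vectors $e_\rho e_\nu$. The images of $\Pi_+$ and $\Pi_-$ are spanned by

$$e_\nu=\sum_\rho e_\rho e_\nu\qquad\text{and}\qquad t_me_\nu=\sum_\rho\pm e_\rho e_\nu,$$

where the sign records the component containing $\rho/\nu$.

Split the basis according to this sign and normalise it. Then

$$N_\tau=\begin{pmatrix}\delta_+&2\tau\,ab^{T}\\2\tau\,ba^{T}&\delta_-\end{pmatrix},$$

where $a$ and $b$ are real vectors with no zero coordinate. The matrices $\delta_\pm$ are diagonal, and all their diagonal entries are distinct.

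Suppose that an eigenvalue $\mu$ is repeated. By symmetry we may assume it is not an entry of $\delta_-$. There is a non-zero eigenvector $(f_+,f_-)$ with $a^Tf_+=0$. The second row gives $f_-=0$, and the first then gives $(\delta_+-\mu)f_+=0$. So $f_+$ has at most one non-zero coordinate, and $a^Tf_+=0$ forces $f_+=0$. This is a contradiction. ∎

Each stage therefore comes with a decomposition of $\mathbb CW$ into orthogonal lines, which we call the *lines of the stage*.

**Lemma 6.3.** *Suppose that $\varepsilon\to0$ and that $(\tau_{kl})$ tends to a stage. Then the set of lines $\ell_w$ tends to the set of lines of that stage. The latter set depends continuously on the stage.*

*Proof.* Pass to a subsequence along which an orthonormal eigenbasis converges. Let $f$ be one of its vectors, with eigenvalue $\mu_k$ for $A_k$. By (6.1), the quantities $(\pm\tau_{kl}-\mu_k)f(w)$ stay bounded, where $w(k)=\pm l$.

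Two different numbers of the form $\pm\tau_{kl}$, at least one of which is unbounded, differ by an unbounded amount. So the limit of $f$ is supported on a single sector.

For positions and values that are not frozen there, the eigenvalues of $A_k$ and $B_l$ stay bounded. Projecting the eigenvalue equations onto the sector shows that the limit is an eigenvector of all the $\bar A_k$ and $\bar B_l$. It therefore spans a line of the stage, which proves the first statement. The second follows by a diagonal argument, since every stage is such a limit. ∎

**Following the lines.** At the first stage the lines are the $\mathbb Cw$. At the last stage they are indexed by pairs $(P,Q)$ of standard bitableaux. Here $P$ records the eigenvalues of the $J_l$ acting on the left, and $Q$ those of the $J_k$ acting on the right.

**Theorem 6.4.** *Continuation along the arc of stages takes the line $\mathbb Cw$ to the line $(P_r(w),Q_r(w))$.*

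*Proof.* At a stage $(i,j,0)$, a line in a sector of the second kind is labelled by $Q$, the chain starting at $\nu$, and the bitableau obtained by extending $P'$ to $\rho$. We claim that the line coming from $\mathbb Cw$ lies in the sector of $w$, and that these three labels are

$$\kappa(0,n),\dots,\kappa(i-1,n);\qquad\kappa(i-1,j),\dots,\kappa(i-1,n);\qquad\kappa(i,0),\dots,\kappa(i,j),\tag{6.2}$$

with repetitions omitted. In a sector of the first kind, the claim is that the labels are the bitableaux $\kappa(\cdot,n)$ and $\kappa(i-1,\cdot)$ of size $i-1$. For $j=n$, the claim describes the pair of bitableaux of size $i$ with which row $i+1$ begins.

We argue by induction, letting $\tau$ decrease from $\infty$ to $0$ at $(i,j)$. If $|w(i)|>j$, or if the value $j$ was deleted, then the sector and its operators do not change. This agrees with (G3).

Otherwise $j$ is renumbered as $m$. The line stays in one joint eigenspace $E(\nu',\nu)$, and by induction $\nu=\kappa(i-1,j)$ and $\nu'=\kappa(i,j-1)$. If $\nu\ne\nu'$, this space is the line $\rho=\nu\cup\nu'$, in agreement with (G3).

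Finally suppose that $\nu=\nu'$. As $\tau\to\infty$, two eigenvalues of $N_\tau$ tend to $\pm\infty$. Their lines tend to the sectors in which $w(i)=\pm j$ is frozen. The other lines tend to lines of the preceding stage, one for each bipartition $\kappa$ obtained by removing a box from $\nu$. The eigenvalue of $\bar A_i$ on such a line is the residue of $\nu/\kappa$.

At $\tau=0$, the eigenvalues are the residues of the addable boxes of $\nu$. By Lemma 6.2 they never cross in between. So continuation is the order-preserving bijection

$$\{-\infty\}\cup\{\text{removable boxes of }\nu\}\cup\{+\infty\}\longrightarrow\{\text{addable boxes of }\nu\}.$$

This is exactly (G1) and (G2), and the claim follows. The theorem is the case $i=j=n$. ∎

**Proof of Theorem 1.2.** First let $r<c<r+1$. By Lemma 6.3 and compactness, for small $\varepsilon$ and every $\sigma$, each eigenline is close to a unique line of any nearby stage. Label the lines of the stages by continuation along the arc. The induced labelling of the eigenlines is then locally constant in $\sigma$, and as $\sigma\to\infty$ it gives $\ell_w$ the label $w$.

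By Theorem 6.4, it follows that for small $\varepsilon$ and $\sigma\to0$ the line $\ell_w$ is close to the line $(P_r(w),Q_r(w))$. In particular, the vector with coordinates $\frac12v_k\,p_w(c,v,0)_k$ is close to the residue sequence of $Q_r(w)$. So elements with different $Q_r(w)$ have different $p_w(c,v,0)$.

By Lemma 5.2, the number of distinct vectors $p_w(c,v,0)$ is $\sum_\lambda\chi_\lambda(1)$. This is the number of standard bitableaux, so $w\mapsto p_w(c,v,0)$ has the same fibres as $Q_r$. The eigenspace of such a fibre is close to the corresponding eigenspace of the $J_k$, so it affords the character given by the shape of $Q_r(w)$.

Lemma 5.2 also shows that the number of distinct eigenvalues is constant as $c$ varies in $(r,r+1)$ and $v$ varies in the chamber. The $p_w$ are continuous and this set of parameters is connected. So the fibres and their characters are constant there. This proves the theorem for $c\notin\mathbb Z$.

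Now let $c=r\ge1$, and let $v$ be generic. Letting the parameter tend to $r$ from either side shows that $p_w(r,v,0)$ is constant on the fibres of both $Q_{r-1}$ and $Q_r$. So every Calogero–Moser left cell is a union of combinatorial cells. Its eigenspace is the limit, as $c$ decreases to $r$, of the sum of the eigenspaces of the fibres of $Q_r$ that it contains. This gives the formula for its character.

By Theorems 1.1 and 2.4(1), each of the two partitions expresses the regular character as a sum of constructible characters, with one summand for each cell. The constructible characters are linearly independent, so the partitions have the same number of cells. As one refines the other, they coincide. ∎

## 7. Applications

We finish by drawing the consequences for Kazhdan–Lusztig cells and for type $D$.

**The conjecture of Bonnafé and Rouquier.**

**Corollary 7.1.** *For the Weyl group of type $B_n$ with equal parameters, the Calogero–Moser left cells are the Kazhdan–Lusztig left cells, and each cell has the same character in the two theories.*

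*Proof.* Combine Theorem 1.2 with Theorem 2.4(2). ∎

For any other $c>0$, Theorem 1.2 shows that the two partitions agree precisely when the description of left cells conjectured in [BGIL] holds for that $c$.

**Cellular characters in type $D$.** Let $W_n'\subset W_n$ be the Weyl group of type $D_n$, and take $c=0$. By [LM], its constructible characters are of two sorts:

- the characters $\frac12\operatorname{Res}\sum_\lambda d_{\lambda b}\chi_\lambda$, for the $b\in B_n$ with at least one cup;
- the two irreducible constituents of $\operatorname{Res}\chi_{(\mu,\mu)}$, for each partition $\mu$ of $n/2$.

By [L1], these are also the characters of its Kazhdan–Lusztig left cells.

**Theorem 7.2.** *The cellular characters of $W_n'$ are the characters of its Kazhdan–Lusztig left cells.*

*Proof.* For $c=0$, the Gaudin elements of $W_n$ are those of $W_n'$. So the eigenspace in $\mathbb CW_n$ for an eigenvalue $p$ is induced from the one in $\mathbb CW_n'$. If the latter has character $\gamma$, Proposition 4.2 gives

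$$\operatorname{Ind}\gamma=\sum_\lambda d_{\lambda b}\chi_\lambda$$

for some $b$, and every $b$ arises in this way.

If $b$ has a cup, then all the $\lambda$ that occur satisfy $\lambda^+\ne\lambda^-$. So every constituent of $\gamma$ is stable under conjugation by $W_n$, and $\gamma=\frac12\operatorname{Res}\operatorname{Ind}\gamma$.

If $b$ has no cup, then $\operatorname{Ind}\gamma=\chi_{(\mu,\mu)}$ for some $\mu$, and $\gamma$ is one of the two constituents of its restriction. Both occur, because the eigenspaces exhaust the regular representation. ∎

**Example 7.3.** Let $n=2$, $s=s_1$ and $t=t_1$. Apart from $\{1\}$ and $\{stst\}$, Theorem 1.2 gives the following cells.

| Parameter | Cells |
|---|---|
| $0<c<1$ | $\{s,ts\}$, $\{sts\}$, $\{t\}$, $\{st,tst\}$ |
| $c=1$ | $\{s,ts,sts\}$, $\{t,st,tst\}$ |
| $c>1$ | $\{s\}$, $\{ts,sts\}$, $\{t,st\}$, $\{tst\}$ |

At $c=1$, the cell $\{s,ts,sts\}$ affords $\chi_{((1),(1))}+\chi_{((1,1),\varnothing)}$. Its two constituents are the two orientations of the single cup in the diagram of $((1),(1))$.
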